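\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{Mthm}{Theorem (Michelsohn)}
\newtheorem*{ABthm}{Theorem (Alessandrini--Bassanelli)}

\newcommand{\p}{\partial}
\newcommand{\bp}{\bar{\partial}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Balanced metrics on smoothings]{Balanced metrics on smoothings of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every small smoothing of a compact normal variety in Fujiki's class $\mathcal C$ with rational singularities carries a balanced metric. The same holds for arbitrary isolated normal singularities in dimension at least three, and for unions of K\"ahler manifolds crossing normally in the pattern of a tree. This extends the theorem of Fu, Li and Yau from conifold transitions of Calabi--Yau threefolds to general geometric transitions in every dimension. When the smoothing has trivial canonical bundle, it therefore solves the supersymmetry equation of Strominger.
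\end{abstract}
\maketitle

\section{Setting and Results}

A supersymmetric compactification of the heterotic string \cite{St,LY} involves a compact complex manifold $X^n$, a nowhere vanishing holomorphic $n$-form $\Omega$, and a hermitian metric $\omega$ with
\begin{equation}\label{eq:susy}
   d\big(\|\Omega\|_\omega\,\omega^{n-1}\big)=0 .
\end{equation}
For $n\ge3$, a conformal change shows that \eqref{eq:susy} is solvable exactly when $X$ is \emph{balanced}, meaning that $d(\omega^{n-1})=0$ for some hermitian metric $\omega$. Fu, Wang and Wu \cite{FWW} asked for a solution with $\|\Omega\|_\omega$ constant in a given balanced class. Their form-type Calabi--Yau equation was solved on K\"ahler manifolds in \cite{TW} and on astheno-K\"ahler manifolds in \cite{STW}.

Both problems presuppose a balanced metric, and on the manifolds of greatest interest it is not evident that there is one. These manifolds come from geometric transitions. One starts from a K\"ahler manifold, contracts some subvarieties, and smooths the resulting singular space \cite{Fr1,NS,FL}. Alternatively, one glues K\"ahler manifolds along divisors and smooths the union \cite{KN,HS}. In general neither the singular space nor its smoothing is K\"ahler.

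The basic result is due to Fu, Li and Yau \cite{FLY}. They contract disjoint $(-1,-1)$-curves in a K\"ahler Calabi--Yau threefold and construct balanced metrics on the small smoothings. This is how $\#_k(S^3\times S^3)$, $k\ge2$, acquires the balanced metric which motivates \cite{FWW}. Their construction, like the later gluing in \cite{GS}, rests on explicit metrics on the conifold, and such models are not available for a general singularity. Even for smooth families something has to be proved: balanced metrics need not persist under deformation \cite{AB1}, although they do under hypotheses of $\p\bp$-lemma type \cite{Wu,FY,AU}. Popovici \cite{Po} conjectured that every $\p\bp$-manifold is balanced, which would cover many of the smoothings above.

Our results require no model metric, no condition on the canonical bundle, and no knowledge of the Hodge theory of the smoothing. By a \emph{deformation} of a compact complex space $X_0$ of pure dimension $n\ge 2$ we mean a proper flat map $\pi:\cX\to\Delta$ with connected fibres $X_t$, where $\Delta$ is a ball in some $\mathbb C^m$ and $X_0$ is the fibre over $0$. We say that \emph{the smoothings of $X_0$ are balanced} if, in every deformation, all smooth fibres over some neighbourhood of $0$ are balanced. A compact space is in \emph{class $\mathcal C$} if it is bimeromorphic to a compact K\"ahler manifold. Every Moishezon space is in class $\mathcal C$.

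\begin{theo}\label{th:normal}
Let $X_0$ be a compact normal space of dimension $n$ in class $\mathcal C$. Assume that either
\begin{enumerate}
\item $X_0$ has rational singularities, or
\item $n\ge3$ and the singularities of $X_0$ are isolated.
\end{enumerate}
Then the smoothings of $X_0$ are balanced.
\end{theo}

Canonical singularities are rational. So the theorem applies to every transition from a K\"ahler Calabi--Yau manifold through a crepant contraction, whatever is contracted and whether or not the singularities are isolated. For threefolds the transition may also start from a non-K\"ahler manifold, such as those of \cite{FLY} for which the $\p\bp$-lemma is proved in \cite{Fr2,Li}:

\begin{theo}\label{th:three}
Let $X_0$ be a compact normal threefold with isolated singularities. If some resolution of $X_0$ is balanced and satisfies the $\p\bp$-lemma, then the smoothings of $X_0$ are balanced.
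\end{theo}

For the second kind of transition we have the following result.

\begin{theo}\label{th:nc}
Let $X_0=\bigcup_i Y_i$ be a simple normal crossing space without triple points. Suppose that the components $Y_i$ carry K\"ahler forms $\omega_i$ such that
\begin{equation}\label{eq:match}
   \int_D\omega_i^{n-1}=\int_D\omega_l^{n-1}
\end{equation}
for all $i\ne l$ and every connected component $D$ of $Y_i\cap Y_l$. Then the smoothings of $X_0$ are balanced.
\end{theo}

If the dual graph of $X_0$ is a tree, \eqref{eq:match} can always be arranged by rescaling the $\omega_i$. In particular the theorem covers two K\"ahler manifolds meeting along a connected divisor, as in the construction of non-K\"ahler Calabi--Yau threefolds with arbitrarily large $b_2$ in \cite{HS}.

\begin{coro}
In the situation of any of the three theorems, let $n\ge 3$ and let $X_t$ be a nearby smooth fibre with a nowhere vanishing holomorphic $n$-form $\Omega$. Then \eqref{eq:susy} has a solution on $X_t$.
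\end{coro}

Indeed, if $\omega$ is balanced, then $\|\Omega\|_\omega^{-2/(n-2)}\omega$ is a solution. Its Bismut connection has holonomy in $SU(n)$ \cite{St,LY}.

Neither normality in Theorem~\ref{th:normal} nor condition \eqref{eq:match} can simply be dropped. As in Kodaira's example \cite{Ko}, the Hopf surfaces $(\mathbb C^2\setminus 0)/(z\sim t^rz)$ degenerate, as $t\to0$, to a cycle of $r$ copies of the Hirzebruch surface $\mathbb F_1$. For $r=1$ the limit is irreducible with projective normalization. Products with $\mathbb P^{n-2}$ give non-balanced smoothings in every dimension. We do not know whether Theorem~\ref{th:normal} holds for all normal singularities, and we do not treat triple points. We also make no claim about the further normalization $\|\Omega\|_\omega=\text{const}$ of \cite{FWW}. What we prove is the hypothesis under which that problem is posed.

Our proof does not construct the metric. We assume that a sequence of smooth fibres is not balanced and pass to the limit in Michelsohn's obstruction currents. The main point is to keep the $(2,0)$-parts of these currents, which have no sign and no a priori bound, and to control them by a Hartogs argument. The limit is then shown to vanish on a resolution. This second step builds on the treatment of modifications by Alessandrini and Bassanelli \cite{AB2,AB3} and on the negativity lemma of birational geometry \cite[Lemma 3.39]{KM}. Positive currents and the negativity lemma have also been used recently by Fu and Xia \cite{FX}, who pass from a balanced singular space to its resolutions.

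Section~\ref{se:compact} constructs the limit for an arbitrary reduced central fibre. Section~\ref{se:vanish} proves that it vanishes, first in the normal case, which gives Theorems~\ref{th:normal} and~\ref{th:three}, and then in the normal crossing case, which gives Theorem~\ref{th:nc}.

\section{Compactness}\label{se:compact}

We normalize $d^c$ so that $dd^c=\frac{\sqrt{-1}}{2\pi}\p\bp$, and we call a current \emph{pluriclosed} if $dd^c$ annihilates it. An \emph{obstruction} on a complex manifold is a $d$-exact real current of degree two,
\[
   \Theta=T+\sigma+\bar\sigma,\qquad T\ \text{of type }(1,1),\quad \sigma\ \text{of type }(2,0),
\]
such that $T\ge0$. Since $\Theta$ is closed,
\begin{equation}\label{eq:dbar}
   \bp\sigma=-\p T,\qquad dd^cT=0 .
\end{equation}
We use the following criterion \cite{Mi}.

\begin{Mthm}
A compact complex manifold is balanced if and only if $T=0$ for every obstruction on it.
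\end{Mthm}

We shall prove more than this requires, namely that the nearby smooth fibres carry no nonzero obstruction at all.

Throughout this section $X_0$ is reduced, $U$ is its regular locus, and $\pi:\cX\to\Delta$ is a deformation. Forms and currents on $\cX$ are defined by local embeddings, and the mass $\|T\|$ is taken with respect to a fixed hermitian metric on $\cX$. By flatness, $\cX$ has coordinates $(w,t)$ near each point of $U$. Given currents on smooth fibres $X_{t_j}$ with $t_j\to0$, we say that they are \emph{bounded}, or \emph{converge}, on an open subset of $U$ if their coefficients in these coordinates do so as distributions in $w$.

\begin{lemm}\label{le:limit}
Let $t_j\to0$, and let $\Theta_j=T_j+\sigma_j+\bar\sigma_j$ be nonzero obstructions on smooth fibres $X_{t_j}$. After multiplying the $\Theta_j$ by positive constants and passing to a subsequence, the following hold.
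\begin{enumerate}
\item The $T_j$ converge on $\cX$ to a positive pluriclosed current $T_\infty$ of bidimension $(n-1,n-1)$, supported on $X_0$.
\item The $\Theta_j$ converge on $U$ to an obstruction $\Theta=T+\sigma+\bar\sigma$, and $T_\infty=T$ away from $\Sing X_0$.
\item Either $T_\infty\ne0$ or $\sigma\ne0$.
\end{enumerate}
\end{lemm}

The proof needs two propositions. For a polydisc $P=\{|z_1|<r\}\times P'$ in $\mathbb C^n$, let $P^\sharp=\{r/2<|z_1|<r\}\times P'$.

\begin{prop}\label{pr:hartogs}
Let $\tau_j$ be $(2,0)$-currents on $P$. If $\bp\tau_j$ is bounded on $P$ and $\tau_j$ is bounded on $P^\sharp$, then $\tau_j$ is bounded on $P$.
\end{prop}

\begin{proof}
Let $F_j$ be a coefficient of $\tau_j$. Let $\chi(z_1)$ have compact support in $\{|z_1|<r\}$ and equal $1$ on $\{|z_1|\le 3r/4\}$. Then
\[
   \chi F_j=\frac1{\pi z_1}*\Big(\chi\frac{\p F_j}{\p\bar z_1}+\frac{\p\chi}{\p\bar z_1}F_j\Big),
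\]
where the convolution is in the first variable. Both terms in the bracket are bounded, and their $z_1$-supports lie in a fixed compact set.
\end{proof}

A \emph{projection} at $x\in X_0$ is a holomorphic map $g:\cV\to P$, defined on a neighbourhood $\cV$ of $x$ in $\cX$, such that $(g,\pi)$ is proper and finite over $P\times\Delta'$ for a smaller ball $\Delta'$. A generic linear map in a local embedding gives one. The germ $g(\Sing X_0)$ is a proper analytic subset of $\mathbb C^n$. We choose the $z_1$-axis so that it meets this germ at most at the origin. We can then choose $P$ so that
\begin{equation}\label{eq:shell}
   X_0\cap g^{-1}(P^\sharp)\Subset U .
\end{equation}
Let $g_j$ be the restriction of $g$ to $X_{t_j}\cap\cV$. For a holomorphic function $\phi$ on $\cV$, equation \eqref{eq:dbar} gives
\begin{equation}\label{eq:trace}
   \bp\,(g_j)_*(\phi\sigma_j)=-\p\,(g_j)_*(\phi T_j)+(g_j)_*(d\phi\wedge T_j).
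\end{equation}
If the masses $\|T_j\|$ are bounded, then so is the right side, because $g$ and $\phi$ are holomorphic on the total space.

\begin{prop}\label{pr:spread}
There is an open set $W\Subset U$ with the following property. If the masses $\|T_j\|$ are bounded and $\sigma_j$ is bounded on $W$, then $\sigma_j$ is bounded on $U$.
\end{prop}

\begin{proof}
Cover $X_0$ by the domains of finitely many projections, and let $W$ be the union of the sets in \eqref{eq:shell}. Fix one of these projections. For every $\phi$, the currents $(g_j)_*(\phi\sigma_j)$ are bounded on $P^\sharp$. By \eqref{eq:trace} and Proposition~\ref{pr:hartogs}, they are bounded on $P$.

Outside a hypersurface of $P$, the map $g|_{X_0}$ is an unramified covering by points of $U$, say of degree $e$. Let $p$ lie outside this hypersurface. Then $(g,\pi)$ is an $e$-sheeted covering near $(p,0)$. Choose $\phi$ with distinct values at the $e$ points over $(p,0)$. Marking the sheets by an index $i$, we have near $p$
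\[
   (g_j)_*(\phi^l\sigma_j)=\sum_{i=1}^e\big(\phi^{(i)}\big)^l\,\sigma_j^{(i)},\qquad l=0,\dots,e-1 .
\]
The Vandermonde matrix of this system has a smooth inverse near $(p,0)$. Hence $\sigma_j$ is bounded on every sheet.

Thus $\sigma_j$ is bounded on $U\cap\cV$ outside a hypersurface. Each point of that hypersurface is the centre of a coordinate polydisc $Q$ in $U$ such that $Q^\sharp$ avoids the hypersurface. Apply Proposition~\ref{pr:hartogs} on $Q$, using \eqref{eq:dbar}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:limit}]
Measures in real dimension $2n$ lie locally in the Sobolev space $H^{-n-1}$. By \eqref{eq:dbar} and the ellipticity of $\bp$ on $(2,0)$-forms, so does $\sigma_j$. Take finitely many charts $(w,t)$ with cutoff functions $\zeta_a(w)$, such that the sets $\{\zeta_a>0\}$ cover $\overline W$. Put
\[
   \lambda_j=\|T_j\|+\sum_a\|\zeta_a\sigma_j\|_{H^{-n-2}} .
\]
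If $\lambda_j=0$, then $T_j=0$ and $\sigma_j$ is a holomorphic form vanishing on an open set, so $\Theta_j=0$. Hence we may rescale so that $\lambda_j=1$.

The masses are now bounded, which gives (1). As $\pi$ is proper, $\|T_j\|\to\|T_\infty\|$. By Proposition~\ref{pr:spread}, $\sigma_j$ is bounded on $U$. It is therefore bounded in some Sobolev space on each relatively compact subset. Since $\bp\sigma_j$ is bounded in $H^{-n-2}_{\rm loc}$, the interior elliptic estimate bounds $\sigma_j$ in $H^{-n-1}_{\rm loc}$. A subsequence converges strongly in $H^{-n-2}_{\rm loc}$ to a current $\sigma$ on $U$. The identity $\lambda_j=1$ passes to the limit, which proves (3).

It remains to show that $\Theta$ is exact. Let $\Psi$ be a closed $(2n-2)$-form with compact support in $U$. The family is smoothly trivial near $\supp\Psi$, so $\Psi$ is a smooth limit of closed forms $\Psi_j$ on $X_{t_j}$ supported near $\supp\Psi$. Then $\Theta(\Psi)=\lim\Theta_j(\Psi_j)=0$. By de Rham duality, $\Theta$ is exact on $U$.
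\end{proof}

\section{Vanishing}\label{se:vanish}

From now on $T_\infty$ and $\Theta=T+\sigma+\bar\sigma$ are as in parts (1) and (2) of Lemma~\ref{le:limit}. We shall show that $T_\infty=0$ and $\sigma=0$ under the hypotheses of each theorem. This contradicts part (3), so all smooth fibres near $X_0$ are balanced by Michelsohn's theorem.

A positive pluriclosed current of bidimension $(q,q)$ has mass at most $Cr^{2q}$ on balls of radius $r$, locally uniformly in the centre \cite{Sk}. Consequently,
\begin{equation}\label{eq:nomass}
   T_\infty\ \text{has no mass on analytic sets of dimension at most } n-2 .
\end{equation}

The next proposition serves both cases. The cutoff argument in its proof is of a familiar kind; compare \cite{DS}.

\begin{prop}\label{pr:extend}
Let $Y^n$ be a compact $\p\bp$-manifold, and let $E=\bigcup E_i$ be a divisor with a K\"ahler neighbourhood. Let $T+\sigma+\bar\sigma$ be an obstruction on $Y\setminus E$ such that $T$ has finite mass on $Y$. Then the extension $\widetilde T$ of $T$ by zero is pluriclosed, and we can write
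\begin{equation}\label{eq:decomp}
   \widetilde T=\alpha+\bp\xi+\p\bar\xi
\end{equation}
with $\alpha$ a smooth closed real $(1,1)$-form and $\xi$ a $(1,0)$-current. For any such decomposition:
\begin{enumerate}
\item $\sigma'=\sigma-\p\xi$ is a closed holomorphic $2$-form on $Y\setminus E$, and $\alpha+\sigma'+\bar\sigma'$ is exact on $Y\setminus E$.
\item If $\sigma'$ extends holomorphically to $Y$, then $\sigma'=0$ and $[\alpha]=\sum a_i[E_i]$ in $H^2(Y,\mathbb R)$ for some real numbers $a_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\omega$ be a K\"ahler form on a neighbourhood $N$ of $E$, and let $s$ be the canonical section of $\mathcal O(E)$. Choose a metric on this bundle such that $\varphi=\log|s|^2$ is nonpositive and vanishes outside a compact subset of $N$. Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi(0)=1$. The functions $u_k=\chi(\varphi/k)$ vanish near $E$ and increase to $1$ on $Y\setminus E$. They satisfy
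\[
   dd^cu_k\ge-\frac Ck\,\omega,\qquad dd^c(u_k^2)\ge 2\,du_k\wedge d^cu_k-\frac Ck\,\omega .
\]
The forms $dd^cu_k\wedge\omega^{n-2}$ and $dd^c(u_k^2)\wedge\omega^{n-2}$ are closed, of type $(n-1,n-1)$, and compactly supported in $N\setminus E$. Since the obstruction is exact, $T$ annihilates both. It follows that $T\wedge dd^cu_k$ and $T\wedge du_k\wedge d^cu_k$ have mass $O(1/k)$.

For a smooth $(n-2,n-2)$-form $\psi$ on $Y$ we have $T(dd^c(u_k\psi))=0$. Expand this identity. The terms containing derivatives of $u_k$ tend to zero, by the above bounds and the Cauchy--Schwarz inequality. Hence $\widetilde T(dd^c\psi)=0$. On a $\p\bp$-manifold every Aeppli class has a smooth closed representative, which gives \eqref{eq:decomp}.

On $Y\setminus E$,
\[
   T+\sigma+\bar\sigma-d(\xi+\bar\xi)=\alpha+\sigma'+\bar\sigma' .
\]
The right side is thus exact. Comparing types in its differential gives $\bp\sigma'=\p\sigma'=0$, which proves (1). The kernel of $H^2(Y,\mathbb R)\to H^2(Y\setminus E,\mathbb R)$ is spanned by the classes $[E_i]$, which have type $(1,1)$. So (2) follows from the Hodge decomposition of $Y$.
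\end{proof}

\subsection{Normal case}

Theorems~\ref{th:normal} and~\ref{th:three} are consequences of the following lemma.

\begin{lemm}\label{le:normal}
Let $X_0$ be normal. Let $Z\supset\Sing X_0$ be an analytic set of codimension at least two, and let $f:Y\to X_0$ be a resolution which is an isomorphism over $X_0\setminus Z$. Assume that:
\begin{enumerate}
\item $E=f^{-1}(Z)$ is a simple normal crossing divisor with a K\"ahler neighbourhood;
\item $Y$ is balanced and satisfies the $\p\bp$-lemma;
\item every closed holomorphic $2$-form on $U$ extends holomorphically to $Y$.
\end{enumerate}
Then $T_\infty=0$ and $\sigma=0$.
\end{lemm}

Let us check these hypotheses. In Theorem~\ref{th:normal}, Hironaka's theorems provide $f$ and $Z$ with $Y$ K\"ahler. In Theorem~\ref{th:three}, take $Z=\Sing X_0$ and a resolution projective over $X_0$, so that $E$ has a K\"ahler neighbourhood. Hypothesis (2) then holds because both properties are bimeromorphic invariants of compact threefolds \cite{AB3,YY}.

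Hypothesis (3) does not depend on the resolution. For rational singularities, all holomorphic forms on $U$ extend, by Kebekus and Schnell \cite[Corollary 1.8]{KS}. For isolated singularities we use van Straten and Steenbrink \cite[Theorem 1.3 and Corollary 1.4]{SS}. They show that holomorphic forms of degree less than $n-1$ always extend. They also show that an $(n-1)$-form extends whenever its differential has at most logarithmic poles along $E$, and so in particular when it is closed. This gives (3) for $n\ge3$.

To prove Lemma~\ref{le:normal} we identify $Y\setminus E$ with $X_0\setminus Z$. The metric of $\cX$ degenerates along $E$, so the first task is to bound the mass of $T$ on $Y$. We recall a theorem from \cite{AB3}.

\begin{ABthm}
Let $\nu:M\to P$ be a proper modification of complex manifolds. Every positive pluriclosed $(1,1)$-current on $P$ is the direct image of a positive pluriclosed $(1,1)$-current on $M$.
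\end{ABthm}

\begin{prop}\label{pr:mass}
If $\omega$ is a hermitian metric on $Y$, then $\int_{Y\setminus E}T\wedge\omega^{n-1}<\infty$.
\end{prop}

\begin{proof}
The assertion is local over $X_0$. Let $g:\cV\to P$ be a linear projection at a point $x$, and put $V=\cV\cap X_0$. Then $S=g_*T_\infty$ is a positive pluriclosed $(1,1)$-current on $P$. After shrinking $P$, the flattening theorem \cite{Hi} gives a proper modification $\nu:M\to P$, with $M$ smooth, such that the strict transform
\[
   Y'\subset f^{-1}(V)\times_PM
\]
of $f^{-1}(V)$ is finite over $M$. Let $\widetilde S$ be a positive pluriclosed current on $M$ with $\nu_*\widetilde S=S$.

Remove from $P$ the set $g(Z\cap V)$ and the set over which $\nu$ is not an isomorphism. Both have codimension at least two. Call the remainder $P^\circ$. Over $P^\circ$ we identify $M$ with $P$, $Y'$ with $V$, and $\widetilde S$ with $S$.

Each point of $M$ is the centre of a coordinate ball $B$ whose preimage in $Y'$ is a finite disjoint union of open sets, each mapped into a relatively compact part of a chart of $Y$. Use on each piece a large multiple of the squared norm of the coordinates. This gives a bounded plurisubharmonic function $u$ on the preimage of $B$, which over $P^\circ$ is smooth and satisfies $dd^cu\ge\omega$. Summing $u$ over the fibres of $Y'\to M$ gives a bounded plurisubharmonic function $\psi$ on $B$. Let $\psi_k$ be its regularizations by convolution.

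The measures $\widetilde S\wedge(dd^c\psi_k)^{n-1}$ have bounded mass on a smaller ball $B'$. To see this, replace $\psi_k$ by a regularized maximum with $A(|w|^2-r^2)$, after subtracting a constant. For suitable $A$ and $r$, independent of $k$, the new function equals $\psi_k$ on $B'$ and equals $A(|w|^2-r^2)$ near $\{|w|=r\}$. As $\widetilde S$ is pluriclosed, the total mass on $\{|w|<r\}$ is that of $\widetilde S\wedge(A\,dd^c|w|^2)^{n-1}$. Let $\mu$ be a weak limit of these measures on $B'$.

Suppose that $g$ maps an open set $O\subset V$ biholomorphically onto a subset of $B'\cap P^\circ$. On $g(O)$ we have $S\ge g_*(T|_O)$, and $\psi$ is the sum of $u\circ(g|_O)^{-1}$ and a plurisubharmonic function. Therefore
\[
   \mu\ge g_*\big(T\wedge\omega^{n-1}|_O\big)\qquad\text{on } g(O).
\]
So the mass of $T\wedge\omega^{n-1}$ on the unramified locus of $g$ over $B'\cap P^\circ$ is at most $\mu(B')\deg g$. Finitely many such balls $B'$ cover the preimage under $\nu$ of a neighbourhood of $g(x)$. In view of \eqref{eq:nomass}, the mass near $x$ is finite outside the ramification divisor of $g$.

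Finally, repeat the argument with a second generic linear projection. It is unramified at a general point of each component of the first ramification divisor. The two ramification loci therefore meet in codimension at least two, and \eqref{eq:nomass} finishes the proof.
\end{proof}

Next comes a negativity lemma for pluriclosed currents.

\begin{prop}\label{pr:neg}
Let $\widetilde T$ be a positive pluriclosed $(1,1)$-current on $Y$ with no mass on $E$. Suppose that
\begin{equation}\label{eq:class}
   \widetilde T(\Xi)=\sum_ia_i\int_{E_i}\Xi
\end{equation}
for all smooth closed $(n-1,n-1)$-forms $\Xi$ on $Y$. Then $a_i\le0$ for all $i$.
\end{prop}

\begin{proof}
Write $\sum a_iE_i=D^+-D^-$, with $D^\pm$ effective and without common components, and suppose that $D^+\ne0$. The current $R=\widetilde T+[D^-]$ is positive and pluriclosed, and it has no mass on $D^+$. It agrees with $[D^+]$ on closed $(n-1,n-1)$-forms.

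Among the images under $f$ of the components of $D^+$, let $Z_0$ have the largest dimension $d$. Then $d\le n-2$. Choose a smooth point of $Z_0$ lying on none of the other images. Take a small connected neighbourhood $V$ of this point, disjoint from those images, and a holomorphic map $z:V\to\mathbb C^d$ which takes $Z_0\cap V$ biholomorphically onto a connected open set. Let $\rho\ge0$ be a nonzero bump function on that open set. With $\omega$ a K\"ahler form near $E$, define
\[
   \Gamma=(z\circ f)^*\big(\rho\,(dd^c|z|^2)^d\big)\wedge\omega^{n-2-d}
\]
near $E\cap f^{-1}(V)$. This is a closed, strongly positive $(n-2,n-2)$-form. If $d=0$, it is a positive multiple of $\omega^{n-2}$.

Let $A$ be an irreducible component of $D^+$ in $f^{-1}(V)$. It is an open subset of some $E_i$ with $f(E_i)=Z_0$, so by properness it maps onto $Z_0\cap V$. There are thus finitely many such $A$, and $A\cap\supp\Gamma$ is compact. Let $s$ be the canonical section of $\mathcal O(A)$. Choose a metric on this bundle, with curvature form $c$, and put $\varphi=\log|s|^2$. Let $\chi_k$ be smooth and convex, with $\chi_k(y)=y$ for $y\ge-k$ and $\chi_k$ constant for $y\le-k-2$. The smooth closed form
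\[
   c_k=c+dd^c\chi_k(\varphi)=\big(1-\chi_k'(\varphi)\big)c+\chi_k''(\varphi)\,d\varphi\wedge d^c\varphi
\]
is supported in $\{\varphi\le-k\}$.

Fix a relatively compact neighbourhood $O$ of $A\cap\supp\Gamma$ in the domain of $\Gamma$. For large $k$, the form $c_k\wedge\Gamma$ vanishes near $\p O$. Let $\Xi_k$ be its restriction to $O$, extended by zero to $Y$. Any two of these forms differ by $dd^c$ of a smooth form, so $R(\Xi_k)$ is independent of $k$. Moreover,
\[
   R(\Xi_k)\ge-C\,\|R\|\big(\overline O\cap\{\varphi\le-k\}\big),
\]
and the right side tends to zero because $R$ has no mass on $A$. Hence
\begin{equation}\label{eq:nef}
   \int_{D^+}\Xi_k=R(\Xi_k)\ge0 .
\end{equation}

Now choose a holomorphic function $h\not\equiv0$ on $V$ which vanishes on $Z_0\cap V$. Let $\lambda>0$ be the least number for which
\[
   F=\lambda\operatorname{div}(h\circ f)-D^+
\]
is effective on $f^{-1}(V)$. Let $A'\ne\emptyset$ be the union of the components of $D^+$ whose coefficient in $F$ is zero. Take $A\subset A'$ in the construction above. A principal divisor annihilates the closed, compactly supported form $\Xi_k$. So the Poincar\'e--Lelong formula and \eqref{eq:nef} give
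\[
   \int_{F\cdot A}\Gamma=\int_F\Xi_k=-\int_{D^+}\Xi_k\le0 .
\]
A component of $\supp F\cap A$ mapping onto $Z_0\cap V$ would make the left side positive. Therefore $f(\supp F\cap A')$ is a proper analytic subset of $Z_0\cap V$. Choose $x'\in Z_0\cap V$ outside it.

The fibre $f^{-1}(x')$ lies in $\{h\circ f=0\}=\supp F\cup A'$, and these two closed sets are disjoint on it. The fibre meets $A'$. It also meets $\supp F$, because $\supp F$ contains the strict transform of the hypersurface $\{h=0\}$, which passes through $x'$. But $X_0$ is normal, so the fibre is connected. This contradiction shows that $D^+=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:normal}]
By Proposition~\ref{pr:mass}, we can apply Proposition~\ref{pr:extend} to $\Theta$ on $Y\setminus E$. The closed holomorphic form $\sigma'$ extends across $Z\cap U$ by Hartogs' theorem, and then to $Y$ by hypothesis (3). So $[\alpha]=\sum a_i[E_i]$, and \eqref{eq:decomp} implies \eqref{eq:class}. Proposition~\ref{pr:neg} gives $a_i\le0$. For a balanced metric $\omega$ on $Y$ we obtain
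\[
   \widetilde T(\omega^{n-1})=\sum_ia_i\int_{E_i}\omega^{n-1}\le0 .
\]
Thus $\widetilde T=0$, and $T_\infty=0$ by \eqref{eq:nomass}.

We may now take $\alpha=0$ and $\xi=0$ in \eqref{eq:decomp}. Then $\sigma=\sigma'$ on $Y\setminus E$, and this form vanishes by Proposition~\ref{pr:extend}(2). Since $T=0$, the current $\sigma$ is holomorphic on $U$, so it vanishes on all of $U$.
\end{proof}

\subsection{Normal crossing case}

Theorem~\ref{th:nc} follows from the next lemma.

\begin{lemm}\label{le:nc}
Under the hypotheses of Theorem~\ref{th:nc}, $T_\infty=0$ and $\sigma=0$.
\end{lemm}

Let $D_e$ be the connected components of the double locus. Near a point of $D_e$, the space $\cX$ is a hypersurface $xy=a(z,t)$ with $z\in\mathbb C^{n-1}$ and $a(z,0)=0$. The metric of $\cX$ restricts to a hermitian metric on each $Y_i$, so $T$ has finite mass there. Proposition~\ref{pr:extend} then provides pluriclosed currents
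\[
   \widetilde T_i=\alpha_i+\bp\xi_i+\p\bar\xi_i\quad\text{on } Y_i,
\]
and closed holomorphic forms $\sigma_i'=\sigma-\p\xi_i$ on $Y_i\cap U$.

\begin{prop}\label{pr:nc}
There are constants $m_e\ge0$ such that
\begin{equation}\label{eq:split}
   T_\infty=\sum_i\widetilde T_i+\sum_em_e[D_e].
\end{equation}
Moreover, $\sigma_i'=0$ for all $i$.
\end{prop}

\begin{proof}
The current $R=T_\infty-\sum\widetilde T_i$ is the restriction of $T_\infty$ to $\bigcup D_e$. It is positive and pluriclosed. Let $v$ be one of the coordinates $x,y,t_1,\dots,t_m$, which cut out $D_e$. As $R$ has measure coefficients supported in $\{v=0\}$,
\[
   0=R\big(dd^c(|v|^2\psi)\big)=R\big(dd^c|v|^2\wedge\psi\big)
\]
for every test form $\psi$. By positivity, $R$ annihilates all forms containing $dv$ or $d\bar v$. Hence $R=h[D_e]$ near $D_e$, for a distribution $h\ge0$ on $D_e$. This $h$ is pluriharmonic, and so it is constant. This proves \eqref{eq:split}.

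Next we show that $\sigma_i'$ has at most a simple pole along $D_e$. Say $Y_i=\{y=t=0\}$ locally, and use the projection $g=(x+y,z)$. It identifies each of the two branches of $X_0$ with $P$. The currents $(g_j)_*(x\sigma_j)$ are bounded on $P$ by \eqref{eq:trace} and Proposition~\ref{pr:hartogs}. Let $\tau$ be the limit of a subsequence. Both $x$ and $dx$ vanish on the other branch and on $D_e$. Hence $\tau=x\sigma|_{Y_i}$ off $D_e$. For the same reason, \eqref{eq:trace} and \eqref{eq:split} give, on all of $P$,
\[
   \bp\tau=-\p(x\widetilde T_i)+dx\wedge\widetilde T_i=-x\,\p\widetilde T_i=\bp(x\,\p\xi_i).
\]
So $\tau-x\,\p\xi_i$ is a holomorphic extension of $x\sigma_i'$.

A closed meromorphic form with a simple pole along a smooth divisor is logarithmic. Thus $\sigma'_i$ has a residue $\gamma$, which is a holomorphic $1$-form on $D_e$. Given a loop $\ell$ in $D_e$, integrate the exact form $\alpha_i+\sigma_i'+\bar\sigma_i'$ over the torus of small normal circles along $\ell$. This torus bounds in $Y_i$, so $\alpha_i$ contributes nothing, and we get $\operatorname{Im}\int_\ell\gamma=0$. Therefore $\operatorname{Im}\gamma$ is the differential of a pluriharmonic function on the compact manifold $D_e$, and $\gamma=0$. So $\sigma_i'$ is holomorphic on $Y_i$, and it vanishes by Proposition~\ref{pr:extend}(2).
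\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:nc}]
Let $k_e>0$ be the common value in \eqref{eq:match} for $D=D_e$. In one chart along $D_e$, take a nonnegative top-degree form in the variables $z$, with compact support and integral $k_e$. Pull it back by $z$ and extend it by zero. This gives a closed $(n-1,n-1)$-form $\Lambda_e$ on a small neighbourhood of $D_e$ in $\cX$.

A tubular neighbourhood of $D_e$ in $Y_i$ retracts onto $D_e$. By \eqref{eq:match}, the form $\omega_i^{n-1}-\Lambda_e$ is exact there. So there is a closed real form $\Psi_i$ on $Y_i$, cohomologous to $\omega_i^{n-1}$, which equals $\Lambda_e$ near each $D_e\subset Y_i$. Away from the double locus, extend the $\Psi_i$ to $\cX$ by a smooth trivialization of the family. On a collar around each $D_e$, this extension and $\Lambda_e$ are closed forms with the same restriction to $X_0$. By the relative Poincar\'e lemma, they differ by the differential of a form whose restriction to $X_0$ is zero. Cutting off that form, we obtain a closed real form $\Psi$ near $X_0$ in $\cX$ which equals $\Lambda_e$ near $D_e$ and restricts to $\Psi_i$ on $Y_i$.

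Let $\zeta$ be a cutoff function equal to $1$ near the double locus and supported where $\Psi$ is one of the $\Lambda_e$. Then $\zeta\Psi$ has type $(n-1,n-1)$, and so
\[
   0=\Theta_j(\Psi)=T_j(\zeta\Psi)+\Theta_j\big((1-\zeta)\Psi\big)\longrightarrow T_\infty(\zeta\Psi)+\Theta\big((1-\zeta)\Psi\big).
\]
By Proposition~\ref{pr:nc}, the restriction of $\Theta$ to $Y_i\cap U$ extends to the closed current
\[
   \widehat\Theta_i=\widetilde T_i+\p\xi_i+\overline{\p\xi_i}=\alpha_i+d(\xi_i+\bar\xi_i)
\]
on $Y_i$. For reasons of type, $\widehat\Theta_i(\zeta\Psi_i)=\widetilde T_i(\zeta\Psi_i)$. Using \eqref{eq:split}, and then the fact that $\Psi_i$ is cohomologous to $\omega_i^{n-1}$, we find
\[
   0=\sum_em_ek_e+\sum_i\widehat\Theta_i(\Psi_i)=\sum_em_ek_e+\sum_i\widetilde T_i(\omega_i^{n-1}).
\]
Every term on the right is nonnegative. Hence $T_\infty=0$. We may then choose $\alpha_i=0$ and $\xi_i=0$, and Proposition~\ref{pr:nc} gives $\sigma=0$.
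\end{proof}

\end{document}
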